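# Perfect cloaking for electromagnetic waves using smooth isotropic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** The electromagnetic cloaks obtained from complementary media or from changes of variables are either approximate or singular, and the uniqueness theorems of inverse scattering suggest that this is unavoidable. We show that the obstruction disappears once the cloak may have a rapidly decreasing tail. Given a frequency and a conducting ball of any size, we construct a smooth, positive, lossless, isotropic permittivity and permeability, differing from those of vacuum by Schwartz functions, for which the far field of every plane wave vanishes. Whatever the ball contains is then perfectly cloaked. The tail can be arbitrarily weak, but it cannot be removed. The construction also applies to penetrable radial objects, and any rapidly decreasing sequence of phase shifts can be prescribed in place of zero. It also yields transparent Schwartz potentials in three dimensions. The proof combines a right inverse of the Born approximation, a smoothing property of double scattering near the backward direction, and Brouwer's theorem.

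## 1 Introduction

A cloak is a medium which, added to an object, makes the pair indistinguishable from empty space. For the Maxwell equations at a fixed frequency, two methods have been analyzed in depth. The first uses changes of variables [20, 9]. It is exact, but its coefficients are anisotropic and degenerate at the boundary of the hidden region. Its regularized versions [3], and their enhancement by layered coatings of a conducting ball [1], are approximate.

The second method, proposed by Lai et al. [12], avoids degenerate coefficients. It cancels the object by a complementary medium, which is a mirror image of the object made of negative index material. Nguyen [15] justified this for the Maxwell equations. If the object is $C^2$ and the ratio of the radii in the scheme is large, the error outside the device is of order almost $\delta^{1/2}$, where $\delta$ is the loss. He also proved that such structures hide thin objects placed against them without being adapted to these objects [16, 17]. In all these results invisibility is reached only as $\delta\to0$, a limit in which the fields may blow up.

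One would like a cloak that is both exact and made of regular, positive, isotropic materials. The evidence is against it. Smooth isotropic coefficients which are constant outside a bounded set are determined by measurements at one frequency [19]. For the Schrödinger equation, uniqueness extends to exponentially decreasing potentials [18, 7]. Some room is left, however: Grinevich and Novikov [11] found nonzero Schwartz potentials in two dimensions with zero scattering amplitude at a given energy. In three dimensions, the real transparent potentials known to us go back to Newton and Sabatier [14, 23, 24] and decay only like a fixed power of $|x|$.

In this paper we show that this room suffices for perfect cloaking in the full Maxwell system.

We now describe the setting. Let $B_r\subset\mathbb R^3$ be the open ball of radius $r$ centered at the origin. A *radial object* in $B_b$ is a pair $(\varepsilon_O,\mu_O)$ of radial, piecewise continuous scalar functions on a set $\Omega$, bounded above and below by positive constants and equal to $1$ for $|x|\ge b$. We allow two cases:

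- $\Omega=\mathbb R^3\setminus\bar B_a$ with $0<a<b$, and $\bar B_a$ is a perfect conductor;
- $\Omega=\mathbb R^3$, and $\varepsilon_O,\mu_O$ are constant near the origin.

The main example is the first case with $\varepsilon_O=\mu_O=1$. The conductor decouples its interior from its exterior, so its contents are arbitrary and may include sources.

Fix a shell $\Sigma=\{b_1<|x|<b_2\}$, with $0<b_1<b_2$ and $\bar\Sigma\subset\Omega\cap B_b$, in which $\varepsilon_O=\mu_O=1$. Fix also $R\ge2b$ and $\gamma>0$. A *cloak* is a pair $(w_1,w_2)$ of real radial Schwartz functions such that

$$
\varepsilon:=\varepsilon_O+w_1>0,\qquad \mu:=\mu_O+w_2>0,
$$

$$
w_1=w_2=0\ \text{ outside }\Sigma\cup\{|x|\ge R\},\qquad |w_1|,|w_2|\le\gamma\ \text{ for }|x|\ge R .
$$

It has two parts: a *layer* in $\Sigma$ and a *tail* outside $B_R$.

Let $k>0$, $|\theta|=1$ and $e\perp\theta$, and set $E^{in}=e\,e^{ik\theta\cdot x}$ and $H^{in}=\theta\times E^{in}$. We look for $(E,H)$, locally in $H(\operatorname{curl})$ up to $\partial\Omega$, such that

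$$
\begin{cases}
\nabla\times E=ik\mu H,\quad \nabla\times H=-ik\varepsilon E&\text{in }\Omega,\\
E\times x=0&\text{on }\partial\Omega,\\
(E-E^{in})\times x+|x|(H-H^{in})\to0&\text{as }|x|\to\infty .
\end{cases}\tag{1.1}
$$

Our main result is the following.

**Theorem 1.** *For every $k>0$, every radial object, and all $\Sigma,R,\gamma$ as above, there is a cloak with the following property. For every $\theta$ and $e$, problem (1.1) has a unique solution, and*

$$
|\partial^\alpha(E-E^{in},H-H^{in})(x)|\le C_{\alpha,N}|x|^{-N}\quad\text{for }|x|\ge R+1\text{ and all }\alpha,N .
$$

*In particular, the far field pattern vanishes for all incident directions and polarizations.*

There is no limit to take, and no loss, negative index, anisotropy or degeneracy in the cloak. The layer may be arbitrarily thin and need not touch the object. For a hollow object it may lie in the cavity, as in [12]. Taking $\Omega=\mathbb R^3$ and a smooth object, we see that the uniqueness theorem for the inverse Maxwell problem fails in the Schwartz class.

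Zero is not the only response that can be prescribed. A radial medium scatters through its phase shifts $\sigma_{\ell,p}\in\mathbb R/\pi\mathbb Z$, where $\ell\ge1$ and $p\in\{1,2\}$ is the polarization. Their definition is recalled in Section 2. The next theorem is an exact form, for radial media, of the illusion optics of [13].

**Theorem 2.** *In the setting of Theorem 1, let $\sigma_{\ell,p}$ be real numbers with $\sigma_{\ell,p}=O(\ell^{-N})$ for every $N$. There is a cloak for which the phase shifts of $(\varepsilon,\mu)$ are exactly $\sigma_{\ell,p}$ modulo $\pi$.*

The results have limits. The frequency is fixed, as one expects for a passive cloak (see [6]). The layer is magnetic and may have high contrast. Unlike in [15], a non-radial object must be enclosed in the conductor. Finally, the cloak is not compactly supported, but for the conducting ball no compactly supported cloak of this kind can be exact (Proposition 1).

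The layer will control finitely many phase shifts, and the tail all the others. The tail is found by inverting the Born approximation and treating multiple scattering as a perturbation. This strategy was used in [5] for finitely many directions, and the freedom left in the Fourier components beyond $2k$ is classical [24, 11]. With all directions a new difficulty arises. Near backscattering, the inversion halves the rate of decay, which cancels the gain from the quadratic nonlinearity. We overcome this by splitting the tail into two pieces with different decay. Double scattering by the slower piece turns out to be smooth in the backward direction (Lemma 6). The layer is a fine isotropic laminate, as in [10], and its parameters are chosen by Brouwer's theorem.

Section 2 collects the lemmas, and Section 3 proves both theorems. Section 4 discusses the necessity of the tail, its truncation, and the Schrödinger equation.

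## 2 Preliminaries

By scaling we take $k=1$. Constants may depend on $b$, $R$ and on orders of differentiation and decay, but never on the mode $\nu$ introduced below.

Write $u=(E,iH)$ and $\mathcal M(A,B)=(\nabla\times B,\nabla\times A)$. A pair of functions $W=(w_1,w_2)$ acts by $W(A,B)=(w_1A,w_2B)$. For $W=(\varepsilon-1,\mu-1)$ the Maxwell system becomes

$$
(\mathcal M-1)u=Wu.\tag{2.1}
$$

We use the bilinear pairing $\langle u,v\rangle=\int u\cdot v$ and the Fourier transform $\widehat w(\xi)=\int we^{-i\xi\cdot x}dx$.

We first separate variables. Let $Y_{\ell m}$ be real orthonormal spherical harmonics, and put

$$
\lambda=\ell(\ell+1),\qquad r=|x|,\qquad \hat x=x/r,\qquad X_{\ell m}=\lambda^{-1/2}\,\hat x\times\nabla_{S^2}Y_{\ell m}.
$$

A field has *type* $\nu=(\ell,m,1)$, with $\ell\ge1$, if it has the form

$$
r^{-1}\big(f(r)X_{\ell m},\ g(r)\,\hat x\times X_{\ell m}+f_0(r)Y_{\ell m}\hat x\big).
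$$

Type $(\ell,m,2)$ is obtained by exchanging the two components. We call $(f,g)$ the *profile*. Different types are orthogonal on each sphere, and every solution of (2.1) with radial coefficients is a sum of solutions of these types. For $p=1$, equation (2.1) reads

$$
f'=\mu g,\qquad g'=\Big(\frac{\lambda}{\mu r^2}-\varepsilon\Big)f,\qquad f_0=-\frac{\sqrt\lambda\,f}{\mu r}.\tag{2.2}
$$

For $p=2$ one exchanges $\varepsilon$ and $\mu$.

A solution is *admissible* if it satisfies the conductor condition ($f(a)=0$ for $p=1$, $g(a)=0$ for $p=2$), or, when $\Omega=\mathbb R^3$, if it is square integrable near the origin. The admissible solutions of a given type are the multiples of one real solution.

Let $\psi_\ell=rj_\ell(r)$ and $\chi_\ell=-ry_\ell(r)$, where $j_\ell,y_\ell$ are the spherical Bessel functions. Let $u_\nu$ and $v_\nu$ be the vacuum solutions of type $\nu$ with profiles $(\psi_\ell,\psi_\ell')$ and $(\chi_\ell,\chi_\ell')$. We say that a field is *asymptotic to* $Au_\nu+Bv_\nu$ if the difference of the profiles tends to $0$ at infinity.

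If $\varepsilon-1$ and $\mu-1$ are $O(r^{-4})$, variation of constants shows that each nonzero real solution is asymptotic to a nonzero multiple of $\cos\sigma\,u_\nu+\sin\sigma\,v_\nu$ for some $\sigma$. For the admissible solution, $\sigma$ is the *phase shift*. The eigenvalues of the scattering matrix are the numbers $e^{2i\sigma}$.

All sequences $(d_\nu)$ below are real and independent of $m$, and we also write $d_{\ell,p}$. Set

$$
V_\ell=(2\ell+1)!!\,R^{-\ell},\qquad \|t\|_*=\sup_\nu 2^\ell V_\ell^2|t_\nu| .
$$

Note that $\inf_\ell V_\ell>0$. For fixed $r$, as $\ell\to\infty$,

$$
\psi_\ell\sim\frac{r^{\ell+1}}{(2\ell+1)!!},\qquad \chi_\ell\sim\frac{(2\ell-1)!!}{r^\ell},\qquad \psi_\ell'\sim\frac\ell r\psi_\ell,\qquad\chi_\ell'\sim-\frac\ell r\chi_\ell.\tag{2.3}
$$

The first lemma says that modes of high order hardly see the ball $B_b$.

**Lemma 1.** *Let $u\ne0$ be a real admissible solution of type $\nu$ for a radial object $(\varepsilon,\mu)$ in $B_b$, with profile $(f,g)$.*

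*(i) If $\lambda\ge2\sup_{r<b}r^2\varepsilon\mu$, then $f(b)g(b)\ge c\|u\|^2_{L^2(\Omega\cap B_b)}$, where $c>0$ depends only on the object.*

*(ii) There are $\ell_*$ and $C$, independent of the object, with the following property. If $\ell\ge\ell_*$ and $f(b)g(b)>0$, then outside $B_b$ the field $u$ is a multiple of $u_\nu+t_\nu v_\nu$, where*

$$
|t_\nu|\le\frac{Cb^{2\ell}}{(2\ell+1)!!\,(2\ell-1)!!},\qquad\text{and hence}\qquad 2^\ell V_\ell^2|t_\nu|\le C\ell2^{-\ell}.\tag{2.4}
$$

**Proof.** For $p=1$ we have $(fg)'=\mu g^2+(\lambda/(\mu r^2)-\varepsilon)f^2$. Under the assumption of (i), this is at least $c(f^2+g^2+f_0^2)$. Since $fg$ vanishes at the inner endpoint, (i) follows by integration. The case $p=2$ is the same.

For (ii), we have $t_\nu=-(f\psi_\ell'-g\psi_\ell)/(f\chi_\ell'-g\chi_\ell)$ at $r=b$. For large $\ell$, (2.3) gives $\psi_\ell,\psi_\ell',\chi_\ell>0>\chi_\ell'$. Therefore $|t_\nu|\le\max(\psi_\ell'/|\chi_\ell'|,\psi_\ell/\chi_\ell)$. We conclude by (2.3) and $R\ge2b$. ∎

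We next introduce the real fundamental solution of $\mathcal M-1$:

$$
\Gamma F=(1+\nabla\operatorname{div}+\mathcal M)(\Phi*F),\qquad\Phi(x)=\frac{\cos|x|}{4\pi|x|}.
$$

It is symmetric for $\langle\cdot,\cdot\rangle$ and preserves types. Its symbol is the principal value of $\Pi(\xi)/(|\xi|^2-1)$, where $\Pi$ is a Hermitian matrix polynomial of degree two. For $|\xi|=1$, the range of $\Pi(\xi)$ is $\{(e,i\xi\times e):e\perp\xi\}$.

For integers $q,j\ge0$, set

$$
\|u\|_{q,\pm}=\sum_{|\alpha|\le q}\big\|(1+|x|)^{\pm2}\partial^\alpha u\big\|_{L^2},\qquad[W]_{j,q}=\max_{|\alpha|\le q}\sup_x\,(1+|x|)^{j+4}|\partial^\alpha W|,
$$

and let $\mathcal H^q_\pm$ be the spaces defined by the first norms. Then

$$
\|\Gamma F\|_{q,-}\le C\|F\|_{q,+}.\tag{2.5}
$$

Indeed, $\Phi$ is the sum of a compactly supported kernel, which maps $L^2$ into $H^2$, and a smooth kernel with bounded derivatives, which maps $L^1$ into $W^{2,\infty}$. Moreover, $\Gamma$ commutes with derivatives.

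If $F\in\mathcal H^0_+$ has type $\nu$, variation of constants with $\psi_\ell'\chi_\ell-\psi_\ell\chi_\ell'=1$ shows that the profile of $\Gamma F$ at radius $r$ is

$$
\langle u_\nu,\mathbf 1_{B_r}F\rangle\,(\chi_\ell,\chi_\ell')+\langle v_\nu,\mathbf 1_{\mathbb R^3\setminus B_r}F\rangle\,(\psi_\ell,\psi_\ell').\tag{2.6}
$$

This is the usual expansion of the Green tensor in spherical waves. We also have, for $\rho>0$,

$$
\|u_\nu\|_{q,-}\le C_q,\qquad\|\mathbf 1_{\{|x|>\rho\}}v_\nu\|_{0,-}\le C_\rho\,(2\ell+1)!!\,\rho^{-\ell}.\tag{2.7}
$$

The first bound holds because $u_\nu$ is a superposition of plane waves with a density bounded in $L^2(S^2)$. For the second, the recurrence relations bound the $L^2(S^2)$ norm of $v_\nu(r\,\cdot)$ by $C\max_{|i-\ell|\le1}(j_i^2+y_i^2)^{1/2}(r)$. This quantity decreases in $r$, and (2.3) applies at $r=\rho$.

The next lemma converts decay in $x$ into decay in $\ell$.

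**Lemma 2.** *If $W$ is radial, $v$ has type $\nu$, and $j$ is even, then $Wv$ has type $\nu$ and*

$$
\|Wv\|_{q,+}\le C\ell^{-j}[W]_{j,q}\|v\|_{q+j,-}.
$$

**Proof.** The generators of rotations act on vector fields by $J_iv=(e_i\times x)\cdot\nabla v-e_i\times v$. On fields of type $\nu$ we have $-\sum J_i^2=\lambda$. Thus $v=\lambda^{-j/2}(-\sum J_i^2)^{j/2}v$. For $|\alpha|\le q$, this gives

$$
|\partial^\alpha v|\le C\ell^{-j}(1+|x|)^j\sum_{|\beta|\le q+j}|\partial^\beta v| ,
$$

and the estimate follows. ∎

We now compute the effect of a small tail. Fix a small $c_0\in(0,1/2)$, and let $\mathcal W$ be the convex set of continuous real radial pairs $W$ which vanish in $B_R$ and satisfy $[W]_{0,0}\le c_0$. By (2.5), for $W\in\mathcal W$ the operator $U=(1-\Gamma W)^{-1}$ exists on $\mathcal H^0_-$. It is uniformly bounded and Lipschitz in $W$ for the norm $[\,\cdot\,]_{0,0}$, and $WU$ is symmetric. Put

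$$
\tilde v_\nu=\mathbf 1_{\{|x|>R\}}v_\nu,\qquad\beta_\nu=\langle\tilde v_\nu,WUu_\nu\rangle,\qquad\beta_\nu'=\langle\tilde v_\nu,WU\tilde v_\nu\rangle .
$$

**Lemma 3.** *Let $W\in\mathcal W$ and $\|t\|_*\le1$. If $c_0$ is small enough, then $\alpha_\nu=(1+\beta_\nu)/(1-t_\nu\beta_\nu')$ satisfies $0<|\alpha_\nu|\le CV_\ell$. The field*

$$
\mathbf u_\nu=u_\nu+t_\nu\alpha_\nu v_\nu+\Gamma WU(u_\nu+t_\nu\alpha_\nu\tilde v_\nu)\tag{2.8}
$$

*solves (2.1) in $\mathbb R^3\setminus\{0\}$, equals $\alpha_\nu(u_\nu+t_\nu v_\nu)$ in $B_R\setminus\{0\}$, and is asymptotic to $u_\nu+\kappa_\nu v_\nu$, where*

$$
\kappa_\nu=\langle u_\nu,WUu_\nu\rangle+\rho_\nu,\qquad\rho_\nu=\frac{t_\nu(1+\beta_\nu)^2}{1-t_\nu\beta_\nu'}.\tag{2.9}
$$

*Moreover, $|\rho_\nu|\le C2^{-\ell}\|t\|_*$ and*

$$
|\rho_\nu(W,t)-\rho_\nu(W',t')|\le C2^{-\ell}\big(\|t\|_*[W-W']_{0,0}+\|t-t'\|_*\big).
$$

**Proof.** By (2.7), we have $|\beta_\nu|\le Cc_0V_\ell$ and $|\beta_\nu'|\le Cc_0V_\ell^2$. The Lipschitz constants of $\beta_\nu$ and $\beta_\nu'$ in $W$ are at most $CV_\ell$ and $CV_\ell^2$. Hence $|t_\nu\beta_\nu'|\le1/2$ for small $c_0$, and the upper bounds follow.

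Since $U=1+\Gamma WU$, the field $\mathbf u_\nu$ equals $U(u_\nu+t_\nu\alpha_\nu\tilde v_\nu)$ outside $B_R$. It therefore solves (2.1). By (2.6), the coefficient of $u_\nu$ in $B_R$ is $1+\beta_\nu+t_\nu\alpha_\nu\beta_\nu'=\alpha_\nu$. By (2.6) and the symmetry of $WU$, the coefficient of $v_\nu$ at infinity is

$$
t_\nu\alpha_\nu+\langle u_\nu,WUu_\nu\rangle+t_\nu\alpha_\nu\beta_\nu=\kappa_\nu .
$$

In particular $\mathbf u_\nu\ne0$, so $\alpha_\nu\ne0$ by uniqueness for (2.2). ∎

The Born term $\langle u_\nu,Wu_\nu\rangle$ is best inverted in terms of plane waves. For real $e\perp\theta$, the plane wave $u_{\theta,e}=(e,i\theta\times e)e^{i\theta\cdot x}$ has the expansion

$$
u_{\theta,e}=4\pi\sum_{\ell,m}i^\ell\Big[\big(e\cdot X_{\ell m}(\theta)\big)u_{\ell,m,1}+i\big((\theta\times e)\cdot X_{\ell m}(\theta)\big)u_{\ell,m,2}\Big],\tag{2.10}
$$

which converges in $\mathcal H^0_-$.

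Let $\mathsf K$ be a continuous bilinear form on $\mathcal H^0_-$ which is diagonal on the fields $u_\nu$, with entries $d_\nu=O(\ell^{-5})$. Take unit vectors $\theta,\theta'$ in the plane $x_3=0$, and put $s=|\theta'-\theta|$ and $c=\theta\cdot\theta'=1-s^2/2$. Let $S_\perp$ and $S_\parallel$ be the values of $\mathsf K(u_{\theta,e},\overline{u_{\theta',e'}})$ for $(e,e')=(e_3,e_3)$ and for $(e,e')=(e_3\times\theta,e_3\times\theta')$.

With $P_\ell$ the Legendre polynomials, set $\pi_\ell=P_\ell'(c)$ and $\tau_\ell=cP_\ell'(c)-(1-c^2)P_\ell''(c)$. Differentiating the addition theorem for $P_\ell$ and using (2.10) gives Mie's formulas (see [4, Chapter 4]):

$$
S_\perp=4\pi\sum_\ell\frac{2\ell+1}\lambda(d_{\ell,1}\tau_\ell+d_{\ell,2}\pi_\ell),\qquad S_\parallel=4\pi\sum_\ell\frac{2\ell+1}\lambda(d_{\ell,1}\pi_\ell+d_{\ell,2}\tau_\ell).
$$

We have $\tau_\ell\pm\pi_\ell=\pm(1\pm c)\big(P_\ell'\mp(1\mp c)P_\ell''\big)$. Define a pair $\mathcal Ad=(h_1,h_2)$ of even functions of $s\in[-2,2]$ by

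$$
h_1\pm h_2=\pm4\pi\sum_\ell\frac{2\ell+1}\lambda(d_{\ell,1}\pm d_{\ell,2})\big(P_\ell'(c)\mp(1\mp c)P_\ell''(c)\big).\tag{2.11}
$$

Then

$$
S_\perp=h_1+ch_2,\qquad S_\parallel=ch_1+h_2.\tag{2.12}
$$

Set $I=[-2,2]$ and $I'=[-1.95,1.95]$. Let $\mathcal B_n$ be the Banach space of pairs of real even functions on $I$ with finite norm

$$
\|h\|_n=\|h\|_{C^{4n+4}(I)}+\|h\|_{C^{6n+4}(I')} .
$$

**Lemma 4.** *(i) The map $\mathcal A$ is injective.*

*(ii) If $W$ is real and radial, $[W]_{6,0}<\infty$, and $d_\nu=\langle u_\nu,Wu_\nu\rangle$, then $\mathcal Ad(|\xi|)=\widehat W(\xi)$ for $|\xi|\le2$.*

*(iii) Let $n\ge11$. Then*

$$
\|\mathcal Ad\|_{n+1}\le C\sup_\nu\ell^{10n}|d_\nu|,\qquad\|\mathcal Ad\|_{C^{6n+10}(I')}\le C\sup_\nu\ell^{8n}|d_\nu| .
$$

**Proof.** For either sign, the functions $\tau_\ell\pm\pi_\ell$ are nonzero and mutually orthogonal in $L^2(-1,1)$ [4, Chapter 4]. This gives (i).

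For (ii), Lemma 2 gives $d_\nu=O(\ell^{-6})$. For $\mathsf K(u,v)=\langle v,Wu\rangle$, direct integration gives $S_\perp=\widehat w_1+c\,\widehat w_2$ and $S_\parallel=c\,\widehat w_1+\widehat w_2$, evaluated at $\theta'-\theta$. Now compare with (2.12).

For (iii), the function multiplying $d_{\ell,1}\pm d_{\ell,2}$ in (2.11) is a polynomial in $s$ of degree at most $2\ell$, bounded by $C\ell^3$ on $I$. By Markov's inequality, its $C^q(I)$ norm is at most $C\ell^{3+2q}$. By Bernstein's inequality, its $C^q(I')$ norm is at most $C\ell^{3+q}$. It remains to note that $2(4n+8)+5\le10n$ and $(6n+10)+5\le8n$ for $n\ge11$. ∎

The next lemma provides a right inverse of the Born map whose values vanish in $B_R$.

**Lemma 5.** *There are linear maps $h\mapsto W_h^\sharp$ and $h\mapsto W_h^\flat$, the same for all $n\ge 11$, from $\mathcal B_n$ into smooth real radial pairs, such that:*

*(i) $W_h:=W_h^\sharp+W_h^\flat$ vanishes in $B_R$, and $\widehat{W_h}(\xi)=h(|\xi|)$ for $|\xi|\le2$;*

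*(ii) $[W_h^\sharp]_{4n,q}+[W_h^\flat]_{6n,q}\le C_{n,q}\|h\|_n$ for every $q$;*

*(iii) $\widehat{W_h^\sharp}$ is supported in $\{1.9\le|\xi|\le2.1\}$ and bounded by $C\|h\|_n$.*

**Proof.** Take an even cutoff $\zeta_0$, equal to $1$ on $[-1.9,1.9]$ and supported in the interior of $I'$. Seeley's extension operator [25] is bounded on every $C^q$. Use it to extend $(1-\zeta_0)h$ to an even function $h^\sharp$ supported in $\{1.9\le|s|\le2.1\}$. Let $W_h^\sharp$ and $W^0$ have Fourier transforms $h^\sharp(|\xi|)$ and $(\zeta_0h)(|\xi|)$.

If $\widehat w(\xi)=G(|\xi|)$, with $G\in C^N_c(-3,3)$ even, then

$$
rw(r)=\frac1{4\pi^2}\int_{\mathbb R}sG(s)\sin(rs)\,ds .
$$

Integration by parts gives $|\partial^\alpha w|\le C_\alpha(1+|x|)^{-N}\|G\|_{C^N}$ for every $\alpha$. So $W_h^\sharp$ and $W^0$ satisfy the bounds in (ii) and (iii).

It remains to clear the ball $B_R$, for which we use an argument in the spirit of [2]. Let $\zeta\in C_c^\infty$ be radial, with $0\le\zeta\le1$ and $\zeta=1$ on $B_R$. Let $\mathsf P$ be a Fourier multiplier with a radial $C_c^\infty$ symbol, which takes values in $[0,1]$ and equals $1$ for $|\xi|\le2$.

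The operator $\zeta\mathsf P\zeta$ is compact and nonnegative on $L^2$, with norm at most $1$. If $\zeta\mathsf P\zeta z=z$, then

$$
\|z\|^2=(\mathsf P\zeta z,\zeta z)\le\|\zeta z\|^2\le\|z\|^2 .
$$

Equality forces both $\zeta z$ and its Fourier transform to have compact support, so $z=0$. Thus $1-\zeta\mathsf P\zeta$ is invertible, and we can solve

$$
z=\zeta\,(W_h^\sharp+W^0+\mathsf P\zeta z).
$$

The solution is real, radial, smooth and supported in $\operatorname{supp}\zeta$. All its derivatives are bounded by multiples of $\|h\|_n$.

The Schwartz function $(1-\mathsf P)\zeta z$ equals $W_h^\sharp+W^0$ in $B_R$, and its Fourier transform vanishes for $|\xi|\le2$. We may therefore take $W_h^\flat=W^0-(1-\mathsf P)\zeta z$. ∎

Double scattering by $W_h^\sharp$ produces coefficients of size $\ell^{-8n}$. This is too large for the first estimate in Lemma 4(iii), and the following lemma is what allows the iteration to close.

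**Lemma 6.** *Let $n\ge11$, let $h,h'\in\mathcal B_n$, and set $d_\nu=\langle W_{h'}^\sharp u_\nu,\Gamma W_h^\sharp u_\nu\rangle$. Then*

$$
\|\mathcal Ad\|_{n+1}\le C\|h\|_n\|h'\|_n .
$$

**Proof.** We may assume that $\|h\|_n=\|h'\|_n=1$. By Lemmas 2 and 5, (2.5) and (2.7), we have $|d_\nu|\le C\ell^{-8n}$. Lemma 4(iii) gives the required bound on $I'$. It therefore suffices to bound $\mathcal Ad$ in $C^q([1.9,2])$ for every $q$.

Take

$$
\theta=(-\cos\phi,\sin\phi,0),\qquad\theta'=(\cos\phi,\sin\phi,0),\qquad\cos\phi\ge0.95 .
$$

Then $s=2\cos\phi$ and $1+c=2\sin^2\phi$. For the form $\mathsf K(u,v)=\langle W^\sharp_{h'}v,\Gamma W^\sharp_hu\rangle$, each of $S_\perp,S_\parallel$ is a finite sum of integrals

$$
\mathrm{p.v.}\int_{\mathbb R^3}G(|\xi-\theta|)\,G'(|\xi-\theta'|)\,\frac{Q(\xi,\phi)}{|\xi|^2-1}\,d\xi.\tag{2.13}
$$

Here $Q$ is a fixed smooth function, and $G,G'$ are bounded and supported in $[1.9,2.1]$.

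Use as coordinates the distances $\rho=|\xi-\theta|$ and $\rho'=|\xi-\theta'|$, together with the angle $\varphi$ around the line through $\theta$ and $\theta'$. Explicitly,

$$
\xi=(\xi_1,\ \sin\phi+y\cos\varphi,\ y\sin\varphi),\qquad\xi_1=\frac{\rho^2-\rho'^2}{4\cos\phi},\qquad y^2=\rho^2-(\xi_1+\cos\phi)^2,
$$

and $d\xi=\rho\rho'(2\cos\phi)^{-1}d\rho\,d\rho'\,d\varphi$.

For $\rho,\rho'\in[1.9,2.1]$ we have $|\xi_1|<0.22$ and $y>1.45$, while $|\sin\phi|<0.32$. Hence $\xi$ is a smooth function of $(\rho,\rho',\varphi,\phi)$, and $|\xi|>1.1$. So (2.13) is the integral of $G(\rho)G'(\rho')$ against a fixed function which is smooth in $\phi$. All $\phi$-derivatives of $S_\perp$ and $S_\parallel$ are therefore bounded.

By (2.12), both functions are even in $\phi$, and $S_\perp+S_\parallel$ vanishes at $\phi=0$. The sum and the difference of the two components of $\mathcal Ad$ are

$$
\frac{S_\perp+S_\parallel}{2\sin^2\phi}\qquad\text{and}\qquad\frac{S_\perp-S_\parallel}{2\cos^2\phi}.
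$$

These are smooth even functions of $\phi$, with all derivatives bounded. For any smooth even function $Z$,

$$
\phi^{-1}Z'(\phi)=\int_0^1Z''(t\phi)\,dt .
$$

Iterating this identity bounds the derivatives with respect to $\phi^2$, and hence those with respect to $s=2\cos\phi$. ∎

We end this section with the construction of the layer. Fix $\ell_0\ge1$ such that $\lambda\ge2\sup_{r<b}r^2\varepsilon_O\mu_O$ for all $\ell>\ell_0$. List the $L=2\ell_0$ pairs $(\ell,p)$ with $\ell\le\ell_0$ in lexicographic order, as $(\ell_i,p_i)$ for $1\le i\le L$.

The *angle* of a nonzero real profile is a continuous function $\Theta(r)$ such that $(f,g)$ is a positive multiple of $(\sin\Theta,\cos\Theta)$. We fix the admissible solutions and their angles at $r=b_1$, where they do not depend on the layer.

**Lemma 7.** *There are an invertible $L\times L$ matrix $\mathsf T$ and constants $\Lambda_*,C_0$ with the following property. For every compact set $K\subset(\Lambda_*,\infty)^L$, there is a family of smooth positive radial coefficients in $\Sigma$, equal to $1$ near $\partial\Sigma$ and continuous in $\Lambda\in K$, for which the admissible solutions of the object with this layer satisfy:*

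*(i) the vector $\Theta(\Lambda)$ of the angles at $r=b$ of the $L$ listed modes obeys $|\Theta(\Lambda)-\mathsf T\Lambda|\le C_0$;*

*(ii) $f(b)g(b)>0$ for all $\ell>\ell_0$.*

**Proof.** Split $[b_1,b_2]$ into $L$ intervals of equal logarithmic length $\tau$. For the $j$-th interval, choose $\varrho_{j,1},\varrho_{j,2}>0$ such that

- $\ell(\ell+1)<\varrho_{j,p}^2$ if $(\ell,p)$ is among the first $j$ listed pairs;
- $\ell(\ell+1)>\varrho_{j,p}^2$ for every other pair, listed or not.

Let $\Lambda_*=\max\varrho_{j,p}$. On the $j$-th interval, for a large parameter $M$, put

$$
\mu=\frac1r\Big(\Lambda_j+\sqrt{\Lambda_j^2-\varrho_{j,1}^4/\Lambda_j^2}\,\cos Mr\Big),\qquad\varepsilon=\frac1r\Big(\Lambda_j+\sqrt{\Lambda_j^2-\varrho_{j,2}^4/\Lambda_j^2}\,\cos Mr\Big).
$$

Then multiply $\varepsilon-1$ and $\mu-1$ by a smooth cutoff with values in $[0,1]$, which vanishes near the endpoints and equals $1$ at distance more than $1/M$ from them. The resulting coefficients lie between positive constants that are independent of $M$ and of $\Lambda\in K$.

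The mean of $(A+B\cos y)^{-1}$ over a period is $(A^2-B^2)^{-1/2}$. So, as $M\to\infty$,

$$
\varepsilon,\ \mu\rightharpoonup\frac{\Lambda_j}r,\qquad\frac1{\mu r^2}\rightharpoonup\frac{\Lambda_j}{\varrho_{j,1}^2r},\qquad\frac1{\varepsilon r^2}\rightharpoonup\frac{\Lambda_j}{\varrho_{j,2}^2r},
$$

in the sense that the primitives converge uniformly in $r$ and $\Lambda\in K$. By integration by parts and Gronwall's lemma, for each fixed mode the solution of (2.2) converges uniformly to that of a limit system. In the variable $\Lambda_j\log r$, which runs over an interval of length $\tau\Lambda_j$, this system is

$$
\dot f=g,\qquad\dot g=(\lambda/\varrho_{j,p}^2-1)f.\tag{2.14}
$$

Consider the $i$-th listed mode. If $j\ge i$, then (2.14) is an oscillator with frequency $\omega_{ij}=(1-\ell_i(\ell_i+1)/\varrho_{j,p_i}^2)^{1/2}$. Across the interval, the angle increases by $\omega_{ij}\tau\Lambda_j$ up to an error of at most $\pi$. If $j<i$, the system has invariant lines, and the angle changes by at most $\pi$. On $[b_2,b]$ the change of the angle is bounded independently of the layer.

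Set $\mathsf T_{ij}=\tau\omega_{ij}$ for $j\ge i$, and $\mathsf T_{ij}=0$ otherwise. This matrix is triangular with positive diagonal. Property (i) holds for the limit system with a constant independent of $K$. After adding $1$ to this constant, it holds for all large $M$.

Now let $\ell>\ell_0$. The product $fg$ is increasing in the object, by the choice of $\ell_0$, and also for (2.14). So (ii) holds for the limit system. For the actual layer, Lemma 1(i) gives (ii) for all $\ell$ above a threshold independent of $M$ and of $\Lambda\in K$. For the finitely many remaining modes, (ii) holds for large $M$ by uniform convergence on the compact set $K$. ∎

## 3 Proof of Theorems 1 and 2

There are three steps. The first constructs the tail. The second chooses the layer and proves Theorem 2. The third sums the modes and proves Theorem 1.

**Step 1: the tail.** We claim that there is $\eta\in(0,1)$ with the following property.

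*Let $d$ be a rapidly decreasing sequence with $\sup\ell^{110}|d_\nu|\le\eta$. For every $t$ with $\|t\|_*\le\eta$, there is a Schwartz pair $W(t)\in\mathcal W$, with $[W(t)]_{0,0}\le\gamma$, for which the coefficients (2.9) satisfy $\kappa_\nu=d_\nu$ for all $\nu$. The map $t\mapsto W(t)$ is continuous for the norms $\|\cdot\|_*$ and $[\,\cdot\,]_{0,0}$.*

We look for $W=W_h$, and drop the index $h$. Since $U=1+\Gamma W+U\Gamma W\Gamma W$, formula (2.9) becomes

$$
\kappa_\nu=\langle u_\nu,Wu_\nu\rangle+\mathcal N_\nu(h,t),\qquad\mathcal N=\mathcal N^1+\mathcal N^2+\mathcal N^3+\rho,
$$

where

$$
\begin{aligned}
\mathcal N^1_\nu&=\langle W^\sharp u_\nu,\Gamma W^\sharp u_\nu\rangle,\\
\mathcal N^2_\nu&=2\langle W^\sharp u_\nu,\Gamma W^\flat u_\nu\rangle+\langle W^\flat u_\nu,\Gamma W^\flat u_\nu\rangle,\\
\mathcal N^3_\nu&=\langle Wu_\nu,U\Gamma(W\Gamma Wu_\nu)\rangle .
\end{aligned}
$$

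By Lemmas 4(ii) and 5(i), the map $\mathcal A$ sends the Born term to $h$. Since $\mathcal A$ is injective, it suffices to solve

$$
h=\mathcal Ad-\mathcal A\mathcal N(h,t).\tag{3.1}
$$

Let $n\ge11$ and $h\in\mathcal B_n$, and assume that $W\in\mathcal W$. Lemmas 2 and 5, with (2.5) and (2.7), give for every $q$

$$
\|W^\sharp u_\nu\|_{q,+}\le C\ell^{-4n}\|h\|_n,\qquad\|W^\flat u_\nu\|_{q,+}\le C\ell^{-6n}\|h\|_n .
$$

The field $\Gamma Wu_\nu$ has type $\nu$, so a second use of Lemma 2 gives

$$
\|W\Gamma Wu_\nu\|_{0,+}\le C\ell^{-4n}\|h\|_n\|\Gamma Wu_\nu\|_{4n,-}\le C\ell^{-8n}\|h\|_n^2 .
$$

Consequently,

$$
|\mathcal N^2_\nu|\le C\ell^{-10n}\|h\|_n^2,\qquad|\mathcal N^3_\nu|\le C\ell^{-12n}\|h\|_n^3,\qquad|\rho_\nu|\le C2^{-\ell}\|t\|_* .
$$

Only the boundedness of $U$ on $\mathcal H^0_-$ has been used here. Apply Lemma 4(iii) to these three terms and Lemma 6 to $\mathcal N^1$. We obtain

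$$
\|\mathcal A\mathcal N(h,t)\|_{n+1}\le C_n\big(\|h\|_n^2+\|h\|_n^3+\|t\|_*\big).\tag{3.2}
$$

Take $n=11$ and work in the ball $\|h\|_{11}\le\varrho$. For small $\varrho$ we have $[W_h]_{0,0}\le\min(c_0,\gamma)$ on this ball. By (3.2) and Lemma 4(iii), the right side of (3.1) has norm at most $C(\varrho^2+\eta)$.

The terms $\mathcal N^1,\mathcal N^2,\mathcal N^3$ are multilinear in $h$, apart from the factor $U$, which is Lipschitz in $W$. The estimates above and Lemma 3 therefore also give

$$
\|\mathcal A\mathcal N(h,t)-\mathcal A\mathcal N(h',t')\|_{11}\le C(\varrho+\eta)\|h-h'\|_{11}+C\|t-t'\|_* .
$$

Choose $\varrho$ small and then $\eta$ small. The contraction principle gives a solution of (3.1) that depends continuously on $t$.

Finally, $\mathcal Ad$ belongs to every $\mathcal B_n$. If $h\in\mathcal B_n$, then (3.1) and (3.2) show that $h\in\mathcal B_{n+1}$, and no smallness of $\|h\|_n$ is needed for this. By induction $h$ lies in every $\mathcal B_n$. By Lemma 5(ii), $W_h$ is a Schwartz pair. The claim is proved.

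**Step 2: the layer.** Let $\sigma_\nu$ be as in Theorem 2. Choose $\ell_0\ge\ell_*$ so large that Lemma 7 applies and, for all $\ell>\ell_0$,

$$
C\ell2^{-\ell}\le\eta,\qquad\ell^{110}|\tan\sigma_\nu|\le\eta,
$$

where $C$ is the constant in (2.4). Put $d_\nu=\tan\sigma_\nu$ for $\ell>\ell_0$, and $d_\nu=0$ otherwise.

For $W\in\mathcal W$ and each of the $L$ listed modes, consider the solution in $\{r\ge b\}$ which is asymptotic to $\cos\sigma_\nu\,u_\nu+\sin\sigma_\nu\,v_\nu$. Write its profile as $A(\psi_\ell,\psi_\ell')+B(\chi_\ell,\chi_\ell')$. Then $(A,B)$ solves a linear system whose matrix is bounded in $L^1(b,\infty)$ and Lipschitz in $W$ for the norm $[\,\cdot\,]_{0,0}$. So the profile at $r=b$ is Lipschitz in $W$ and bounded away from zero.

Since $\mathcal W$ is bounded and convex, the vector of the corresponding angles at $r=b$ has a continuous determination

$$
\Theta^*:\mathcal W\to\mathbb R^L,\qquad|\Theta^*|\le C_1 .
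$$

The set $\pi\mathsf T^{-1}\mathbb Z^L$ is a lattice of full rank. Hence we can choose $\mathbf n\in\mathbb Z^L$ such that the closed ball $K$ with center $\Lambda^0=\pi\mathsf T^{-1}\mathbf n$ and radius $\|\mathsf T^{-1}\|(C_0+C_1)$ lies in $(\Lambda_*,\infty)^L$. Take the family of layers that Lemma 7 provides for this $K$.

For $\Lambda\in K$ and $\ell>\ell_0$, let $t_\nu(\Lambda)$ be the coefficient in Lemma 1(ii) for the object with its layer. Put $t_\nu(\Lambda)=0$ for $\ell\le\ell_0$. By Lemma 7(ii) and (2.4), we have $\|t(\Lambda)\|_*\le\eta$. Each $t_\nu(\Lambda)$ is continuous, and the bound in (2.4) tends to zero. So $\Lambda\mapsto t(\Lambda)$ is continuous for $\|\cdot\|_*$.

With the tail $W(t(\Lambda))$ of Step 1, the phase shift of every mode with $\ell>\ell_0$ equals $\sigma_\nu$, whatever $\Lambda$ is. For the remaining modes, consider the map

$$
\Lambda\longmapsto\Lambda^0+\mathsf T^{-1}\Big(\Theta^*\big(W(t(\Lambda))\big)-\Theta(\Lambda)+\mathsf T\Lambda\Big).
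$$

It is continuous, and it sends $K$ into itself by Lemma 7(i). By Brouwer's theorem it has a fixed point. At this point,

$$
\Theta(\Lambda)=\Theta^*\big(W(t(\Lambda))\big)+\pi\mathbf n .
$$

Thus, for each listed mode, the admissible solution is proportional at $r=b$ to the solution with the prescribed behavior at infinity. All the phase shifts are now the prescribed ones, and Theorem 2 is proved.

**Step 3: plane waves.** Take the cloak of Step 2 with all $\sigma_\nu=0$, and let $W$ denote its tail.

We first prove uniqueness. Consider the difference of two solutions of (1.1). Its component of type $\nu$ is admissible, so it is asymptotic to $Au_\nu$ for some $A\in\mathbb C$. The radiation condition gives $g-if\to0$. Since $|\psi_\ell'-i\psi_\ell|\to1$, we get $A=0$, and the component vanishes.

For existence, write (2.10) as $u^{in}=\sum c_\nu u_\nu$, where $|c_\nu|\le C\ell$. Let $\mathbf u_\nu$ be the admissible solution asymptotic to $u_\nu$, and set $u=\sum c_\nu\mathbf u_\nu$. For $\ell>\ell_0$ and $r>b$, the field $\mathbf u_\nu$ is given by (2.8). By (2.4), (2.7) and $|\alpha_\nu|\le CV_\ell$,

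$$
\|t_\nu\alpha_\nu\mathbf 1_{\{|x|>b\}}v_\nu\|_{0,-}\le C\ell\,(b/R)^\ell .
$$

Since $\Gamma WU$ is bounded on $\mathcal H^0_-$, the series converges outside $B_b$ in the norm $\|\cdot\|_{0,-}$.

By (2.3) and (2.4), the profile of $\mathbf u_\nu=\alpha_\nu(u_\nu+t_\nu v_\nu)$ at $r=b$ is also $O(\ell(b/R)^\ell)$. Lemma 1(i) then gives convergence in $L^2(\Omega\cap B_b)$. By the equations, the convergence holds locally in $H(\operatorname{curl})$ up to $\partial\Omega$. So $u$ satisfies the Maxwell system and the boundary condition.

It remains to prove the decay. Let $\zeta$ be a smooth radial function which vanishes near $\bar B_b$ and equals $1$ outside $B_R$. Set

$$
z=\zeta\,(u-u^{in}),\qquad F=(\mathcal M-1)z .
$$

Then $F$ is the sum of $Wu$ and a compactly supported $L^2$ field. Hence $(1+|x|)^NF\in L^2$ for every $N$.

Let $z_\nu$ and $F_\nu$ be the components of type $\nu$. The field $z_\nu-\Gamma F_\nu$ solves the vacuum equations in all of $\mathbb R^3$, so it is a multiple of $u_\nu$. On the other hand, $z_\nu$ is asymptotic to $0$. By (2.6), $z_\nu-\Gamma F_\nu$ is therefore asymptotic to $-\langle u_\nu,F\rangle v_\nu$. These two facts force

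$$
z=\Gamma F,\qquad\langle u_\nu,F\rangle=0\quad\text{for all }\nu .
$$

By (2.10), $F$ is orthogonal to all plane waves. This means that $\Pi(\xi)\widehat F(\xi)=0$ for $|\xi|=1$. Since $\widehat F$ belongs to every Sobolev space $H^N$, so does

$$
\widehat z=\frac{\Pi\widehat F}{|\xi|^2-1}.
$$

Thus $(1+|x|)^Nz\in L^2$ for every $N$.

Outside $B_R$ we have $(\mathcal M-1-W)z=Wu^{in}$. The coefficients are smooth and uniformly positive, with bounded derivatives, and the right side is rapidly decreasing. Interior estimates for the Maxwell system on unit balls give the pointwise bounds of Theorem 1. These bounds imply the radiation condition in (1.1). ∎

**Remark 1.** If the tail is cut off smoothly between the radii $T$ and $2T$, it changes by $O(T^{-N})$ in the norm $[\,\cdot\,]_{0,0}$, for every $N$. The phase shifts are Lipschitz in this norm, uniformly in $\nu$. This follows from Lemma 3 for $\ell>\ell_0$, and from the ordinary differential equation argument of Step 2 for the other modes. The scattering matrix of the truncated cloak is therefore within $C_NT^{-N}$ of the identity in operator norm. Its coefficients are bounded above and below independently of $T$.

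## 4 Further discussion

The tail can be made as weak as we wish, but it cannot be absent. The proof uses complex angular momenta, in the manner of Regge [22] and Ramm [21].

**Proposition 1.** *Let $\varepsilon,\mu$ be positive radial $C^1$ functions on $\{|x|\ge a\}$, equal to $1$ for $|x|\ge T$, surrounding the conductor $\bar B_a$. Then infinitely many phase shifts $\sigma_{\ell,1}$ are nonzero modulo $\pi$.*

**Proof.** For $z\in\mathbb C$, let $(f,g)$ solve the first two equations of (2.2) with $\lambda=z^2-1/4$, $f(a)=0$ and $g(a)=1$. This solution is entire and even in $z$. Gronwall's lemma, applied to $((1+|z|)f,g)$, bounds it by $Ce^{C|z|}$ on $[a,T]$.

For imaginary $z$, the function $A=\varepsilon-\lambda/(\mu r^2)$ satisfies $A\ge\varepsilon$ and $|A'|\le CA$. Since $(\mu g^2+Af^2)'=\mu'g^2+A'f^2$, the solution is bounded uniformly in imaginary $z$.

For $\operatorname{Re}z>-1$, define the vacuum solution

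$$
\Psi(r,z)=r^{z+1/2}\sum_{j\ge0}\frac{(-r^2/4)^j}{j!\,(z+1)\cdots(z+j)},
$$

and let $D(z)=(f\,\partial_r\Psi-g\Psi)|_{r=T}$. This function is analytic. It has exponential type in the right half plane and is $O(1+|z|)$ on the imaginary axis. By the Phragmén–Lindelöf principle, $e^{-Cz}D(z)/(1+z)$ is bounded in that half plane for large $C$.

The function $\Psi(\cdot,\ell+1/2)$ is a multiple of $\psi_\ell$. If $\sigma_{\ell,1}=0$ for all large $\ell$, then $D(\ell+1/2)=0$ for all large $\ell$. These zeros violate the Blaschke condition, so $D\equiv0$.

Now take $z=\pm1/2$. We have $\Psi(r,1/2)=\sin r$ and $\Psi(r,-1/2)=\cos r$. The nonzero vector $(f,g)(T)$ is the same for both values of $z$. It would have to be parallel to both $(\sin T,\cos T)$ and $(\cos T,-\sin T)$, which is impossible. ∎

The construction of the tail also gives the three dimensional counterpart of the potentials of Grinevich and Novikov [11]. It shows that exponential decay in [18, 7] cannot be replaced by decay faster than every power.

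**Proposition 2.** *For every $k>0$, there is a nonzero real radial Schwartz function $V$ on $\mathbb R^3$ such that the scattering amplitude of $-\Delta+V$ at the energy $k^2$ vanishes identically.*

**Proof.** Take $k=1$ and write the equation as $(-\Delta-1)u=Wu$, with $W=-V$. The types are now the functions $r^{-1}f(r)Y_{\ell m}$ with $\ell\ge0$, and the profile is $(f,f')$. In all polynomial weights, replace $\ell$ by $\ell+1$. Use

$$
\Gamma F=\Phi*F,\qquad u_\nu=j_\ell Y_{\ell m},\qquad v_\nu=-y_\ell Y_{\ell m},\qquad\mathcal Ad=4\pi\sum_\ell(2\ell+1)d_\ell P_\ell(1-s^2/2).
$$

The value of a diagonal form on the plane waves $e^{i\theta\cdot x}$ and $e^{-i\theta'\cdot x}$ is now $\mathcal Ad(|\theta'-\theta|)$ itself. Formulas (2.5)–(2.7) are unchanged. Lemmas 2–6 hold with the same proofs, where $J_i=(e_i\times x)\cdot\nabla$, $\Pi=1$, the orthogonal functions are the $P_\ell$, and no division by $1\pm c$ is needed. So the claim of Step 1 holds.

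Take a nonzero real radial $V_0\in C_c^\infty(B_b)$ with $|V_0|\le1$, and let $t_\ell$ be the tangents of its phase shifts. For $\lambda>2b^2$, the regular solution satisfies

$$
(ff')'=f'^2+(\lambda/r^2+V_0-1)f^2>0\quad\text{on }(0,b).
$$

Hence (2.4) holds for all $\ell$ above a threshold independent of $V_0$. Each of the finitely many other $t_\ell$ tends to $0$ with $\sup|V_0|$. Thus $\|t\|_*\le\eta$ when $V_0$ is small.

Step 1 with $d=0$ gives a Schwartz function $W$, vanishing in $B_R$, for which all the phase shifts of $V=V_0-W$ are zero. ∎

## References

[1] H. Ammari, H. Kang, H. Lee, M. Lim, S. Yu, *Enhancement of near cloaking for the full Maxwell equations*, SIAM J. Appl. Math. 73 (2013), 2055–2076.

[2] W. O. Amrein, A. M. Berthier, *On support properties of $L^p$-functions and their Fourier transforms*, J. Funct. Anal. 24 (1977), 258–267.

[3] G. Bao, H. Liu, J. Zou, *Nearly cloaking the full Maxwell equations: cloaking active contents with general conducting layers*, J. Math. Pures Appl. 101 (2014), 716–733.

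[4] C. F. Bohren, D. R. Huffman, *Absorption and Scattering of Light by Small Particles*, Wiley, 1983.

[5] A.-S. Bonnet-Ben Dhia, L. Chesnel, S. A. Nazarov, *Non-scattering wavenumbers and far field invisibility for a finite set of incident/scattering directions*, Inverse Problems 31 (2015), 045006.

[6] M. Cassier, G. W. Milton, A. Welters, *Broadband quasistatic passive cloaking: bounds and limitations in the near-field regime*, arXiv:2601.02169.

[7] G. Eskin, J. Ralston, *Inverse scattering problem for the Schrödinger equation with magnetic potential at a fixed energy*, Comm. Math. Phys. 173 (1995), 199–224.

[8] A. Greenleaf, M. Lassas, G. Uhlmann, *On nonuniqueness for Calderón's inverse problem*, Math. Res. Lett. 10 (2003), 685–693.

[9] A. Greenleaf, Y. Kurylev, M. Lassas, G. Uhlmann, *Full-wave invisibility of active devices at all frequencies*, Comm. Math. Phys. 275 (2007), 749–789. (The underlying change of variables originates in [8].)

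[10] A. Greenleaf, Y. Kurylev, M. Lassas, G. Uhlmann, *Isotropic transformation optics: approximate acoustic and quantum cloaking*, New J. Phys. 10 (2008), 115024.

[11] P. G. Grinevich, R. G. Novikov, *Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials*, Comm. Math. Phys. 174 (1995), 409–446.

[12] Y. Lai, H. Chen, Z.-Q. Zhang, C. T. Chan, *Complementary media invisibility cloak that cloaks objects at a distance outside the cloaking shell*, Phys. Rev. Lett. 102 (2009), 093901.

[13] Y. Lai et al., *Illusion optics: the optical transformation of an object into another object*, Phys. Rev. Lett. 102 (2009), 253902.

[14] R. G. Newton, *Construction of potentials from the phase shifts at fixed energy*, J. Math. Phys. 3 (1962), 75–82.

[15] H.-M. Nguyen, *Cloaking using complementary media for electromagnetic waves*, arXiv:1701.02339.

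[16] H.-M. Nguyen, *Cloaking an arbitrary object via anomalous localized resonance: the cloak is independent of the object*, SIAM J. Math. Anal. 49 (2017), 3208–3232.

[17] H.-M. Nguyen, *Cloaking property of a plasmonic structure in doubly complementary media and three-sphere inequalities with partial data*, arXiv:1912.09098.

[18] R. G. Novikov, *The inverse scattering problem at fixed energy for the three-dimensional Schrödinger equation with an exponentially decreasing potential*, Comm. Math. Phys. 161 (1994), 569–595.

[19] P. Ola, L. Päivärinta, E. Somersalo, *An inverse boundary value problem in electrodynamics*, Duke Math. J. 70 (1993), 617–653.

[20] J. B. Pendry, D. Schurig, D. R. Smith, *Controlling electromagnetic fields*, Science 312 (2006), 1780–1782.

[21] A. G. Ramm, *An inverse scattering problem with part of the fixed-energy phase shifts*, Comm. Math. Phys. 207 (1999), 231–247.

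[22] T. Regge, *Introduction to complex orbital momenta*, Nuovo Cimento 14 (1959), 951–976.

[23] P. C. Sabatier, *Asymptotic properties of the potentials in the inverse-scattering problem at fixed energy*, J. Math. Phys. 7 (1966), 1515–1531.

[24] P. C. Sabatier, *Complete solution of the inverse scattering problem at fixed energy*, J. Math. Phys. 13 (1972), 675–699.

[25] R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964), 625–626.
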